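\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\av}[1]{\left\langle #1\right\rangle}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{\sc Theorem}
\newtheorem{corollary}[theorem]{\sc Corollary}
\newtheorem{proposition}[theorem]{\sc Proposition}
\newtheorem{lemma}[theorem]{\sc Lemma}
\newtheorem{problem}[theorem]{\sc Open problem}
\newcommand{\step}[1]{\medskip\par\noindent{\it #1}}

\begin{document}
\title{The vortex is the only solution of the Ginzburg-Landau\\ system in the three-dimensional ball}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Ginzburg-Landau system $-\Delta u=\eps^{-2}(1-|u|^2)u$ in the unit ball of $\R^3$, with $u(x)=x$ on the boundary. The radial vortex $u_\eps=f_\eps(|x|)\frac{x}{|x|}$ was recently shown to be the unique global minimizer of the associated energy. We prove that, for every $\eps>0$, it is the unique \emph{solution}. No minimality, stability, symmetry or energy bound is assumed. More generally, for $\R^M$-valued maps with $M\geq3$, every solution other than the vortex is free of zeros. As a consequence, the vortex sheet is the only bounded stable $\R^3$-valued solution in the cylinders $B^3\times(0,1)^n$. The main tool is a weighted Pohozaev identity, centred at a zero of the solution, which forces this zero to be the centre of the ball.
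\end{abstract}

\tableofcontents

\section{Introduction and main results}

Let $B=B^3$ be the unit ball of $\R^3$, let $M\geq3$ and $\eps>0$, and identify $\R^3$ with $\R^3\times\{0\}\subset\R^M$. This paper is about the critical points $u\in H^1(B;\R^M)$ of the energy
$$
E_\eps(u)=\int_B\Big[\frac12|\nabla u|^2+\frac1{4\eps^2}(1-|u|^2)^2\Big]\,dx
$$
under the degree-one vortex boundary condition, that is, the weak solutions of
\begin{equation}\label{GL}
-\Delta u=\frac1{\eps^2}(1-|u|^2)u\ \text{ in } B,\qquad u(x)=x\ \text{ on }\partial B.
\end{equation}
The nonlinearity is subcritical, so these solutions are smooth in $\overline B$. One of them is the \emph{vortex solution}
$$
u_\eps(x)=f_\eps(|x|)\frac{x}{|x|},
$$
where $f_\eps$ is the unique solution of
\begin{equation}\label{ODE}
g''+\frac2\rho g'-\frac2{\rho^2}g=-\frac1{\eps^2}(1-g^2)g,\qquad g(0)=0,
\end{equation}
that is positive in $(0,1]$ with $g(1)=1$. We also need the profile $F_\eps$ of the entire vortex, i.e., the positive solution of \eqref{ODE} in $(0,\infty)$ with $g(\infty)=1$. Both profiles satisfy $g'>0$, and $g/\rho$ extends to a $C^2$ function that is positive at $\rho=0$ (see \cite{INSZ1,IN1,IN2}).

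\subsection{Uniqueness of the $\R^3$-valued vortex solution}

Our main result describes the whole solution set of \eqref{GL} when $M=3$.

\begin{theorem}\label{thm:main}
Let $M=3$. For every $\eps>0$, the vortex $u_\eps$ is the only solution of \eqref{GL}.
\end{theorem}

Two questions have been asked about the vortex in the ball $B^N$: whether it minimizes the energy, and whether it is the only critical point. For the disc, these are Open Problems 2.2 and 2.1 in the list of Brezis \cite{Br23}. Theorem \ref{thm:main} answers the second and stronger question in dimension $N=3$. The earlier results are as follows.

\medskip
\noindent{\it I. Minimizers.} The minimality question goes back to Bethuel-Brezis-H\'elein \cite[Problem 10]{BBH} for $N=2$ and to Brezis \cite{Br99} for general $N$. It was settled for $N\geq7$ by Ignat-Nguyen-Slastikov-Zarnescu \cite{INSZ2}, and Ignat-Rus \cite{IR} extended this to vortex sheets in cylinders. Local minimality was proved in \cite{IN1}, and minimality among gradient fields for $N\geq4$ in \cite{INN}. In 2026, Chen-Liu-Wei-Yang \cite{CLWY} (for $N=2$) and Ignat-Nguyen \cite{IN2} (for all $N\geq2$) proved that $u_\eps$ is the unique global minimizer for every $\eps>0$. Both proofs compare energies, starting from the minimality of the entire vortex \cite{Mi,MP,Pi}, so they do not exclude critical points of higher energy. We use none of these minimality results, and Theorem \ref{thm:main} contains the case $N=3$ of \cite{IN2}.

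\medskip
\noindent{\it II. Critical points.} For large $\eps$ the energy is strictly convex, and so it has a single critical point. In $B^3$ this happens when $\eps\geq1/\pi$. In the disc, Pacard-Rivi\`ere \cite[Theorem 10.2]{PR} proved uniqueness for sufficiently small $\eps$, and a further partial result is due to Ji-Sheng \cite{JS}. In dimension three, we know of no earlier uniqueness theorem for critical points outside the regime of large $\eps$.

\medskip
Our proof starts from the method of Mironescu \cite{Mi}, which Millot-Pisante \cite{MP} and Pisante \cite{Pi} carried over to higher dimensions. One divides $u$ by a radial profile centred at a zero $x_0$ of $u$ and writes a Pohozaev identity for the quotient. In the whole space one may assume $x_0=0$. In the ball one may not, and the identity acquires boundary terms of order $|x_0|^2$ which need not have the right sign. The new ingredient is a second, \emph{tilted} identity, in which the same nonnegative density is multiplied by the affine weight $1+x\cdot\frac{x_0}{|x_0|}$. Its boundary term contains the negative quantity $-\frac43|x_0|$, which is of \emph{first} order. Using it with the profile $F_\eps$, we get $|x_0|<3\eps^2$. Using both identities with the profile $f_\eps$, we then get $x_0=0$, and the conclusion follows. This works for $\eps^{-2}\geq18$, and a factorization argument covers the range $\eps^{-2}\leq18$. To make the two ranges meet we keep track of constants. All the computations can be checked by hand.

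\subsection{$\R^M$-valued solutions and vortex sheets}

When $M\geq4$, uniqueness fails for small $\eps$, because the minimizers escape in the additional directions \cite[Theorem 10]{IR}. These minimizers have no zeros. We show that the same is true of every solution other than $u_\eps$.

\begin{theorem}\label{thm:zero}
Let $M\geq3$ and $\eps>0$. If a solution $u$ of \eqref{GL} vanishes at some point of $B$, then $u=u_\eps$.
\end{theorem}

Next let $n\geq1$ and consider, as in \cite{IR}, the energy $E_\eps$ on the cylinder $\Omega=B\times(0,1)^n$, with the condition $u(x,z)=x$ imposed only on $\partial B\times(0,1)^n$. A critical point is \emph{stable} if its second variation is nonnegative on all maps in $H^1(\Omega;\R^M)$ that vanish on $\partial B\times(0,1)^n$.

\begin{corollary}\label{cor:sheet}
Let $n\geq1$, $M\geq3$, $\eps>0$, and let $u$ be a bounded stable critical point of $E_\eps$ in $\Omega$. If $M=3$, or if $u$ has a zero, then $u$ is the vortex sheet solution $u(x,z)=u_\eps(x)$.
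\end{corollary}

Our method does not decide whether stability is needed here.

\begin{problem}
Let $M=3$ and $n\geq1$. Is the vortex sheet the only bounded critical point of $E_\eps$ in $\Omega$, for every $\eps>0$?
\end{problem}

Section \ref{sec:prof} contains the estimates on the radial profiles. The two Pohozaev identities are derived in Section \ref{sec:poh}. Theorems \ref{thm:main} and \ref{thm:zero} and Corollary \ref{cor:sheet} are proved in Section \ref{sec:proof}.

\section{Properties of the radial profiles}\label{sec:prof}

From now on $\lambda=\eps^{-2}$. A prime denotes $\frac{d}{d\rho}$ and a dot denotes $\rho\frac{d}{d\rho}$. To a positive solution $g$ of \eqref{ODE} we attach the functions
\begin{gather*}
\phi=\frac1{g^2},\qquad \psi=\phi-1,\qquad \chi=1-g^2,\qquad k=\frac{g'}g,\qquad \sigma=\rho k,\\
y=\lambda\rho^2,\qquad v=y\chi,\qquad \gamma=y\psi.
\end{gather*}
The main interior and boundary errors in our identities will be measured by
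\begin{equation}\label{KPi}
K=\frac{\dot\sigma^2}{g^2(1+\sigma)}\qquad\text{and}\qquad \Pi=2\psi\Big(1-\frac1{\rho^2}\Big)+\frac\lambda2\chi\psi .
\end{equation}
We have $\dot\chi=-2\sigma g^2$ and $\dot\phi=-2\sigma\phi$, and \eqref{ODE} gives
\begin{equation}\label{sig}
(\rho^2g')'=(2-v)g,\qquad \dot\sigma=2-v-\sigma-\sigma^2,\qquad (\rho g^2\dot\sigma)'=2yg^4(\sigma-\psi).
\end{equation}
For both profiles, $\sigma\to1$ and $\dot\sigma\to0$ as $\rho\to0$. We extend $f_\eps$ beyond $\rho=1$ as a maximal solution of \eqref{ODE}. It remains increasing, by the first equation in \eqref{sig}.

The first lemma concerns both profiles.\footnote{For $F_\eps$, the inequalities $\dot\sigma<0$ and $\chi\leq\sigma\leq1$ are also in \cite[Section 3]{IN2}. Explicit algebraic barriers for vortex profiles are a known device, see e.g.\ \cite[Section 5]{LZ}.}

\begin{lemma}\label{lem:prof}
Let $g=F_\eps$ and $I=(0,\infty)$, or $g=f_\eps$ and $I=(0,1]$.
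\begin{enumerate}[(a)]
\item In $I$ we have $\gamma\leq2+\frac{16}{y+8}$, that is, $g^2\geq\frac{y(y+8)}{y^2+10y+32}$. In particular,
\begin{equation}\label{polygon}
\gamma\leq4,\qquad v\leq\tfrac{16}7,\qquad v+\chi\leq\tfrac52,\qquad v+4\chi\leq4 .
\end{equation}
\item $\dot\sigma<0$ near $0$. If $\dot\sigma$ has a first zero $\rho_*$, then $\dot\sigma>0$ and $\sigma>\psi$ for all $\rho>\rho_*$ in the interval of existence of $g$.
\item In $I$ we have $\sigma\geq\chi$ and $\dot\sigma\geq-\frac85g^2$.
\item If $g=F_\eps$, then $\dot\sigma<0$, $\sigma\leq\min(1,2\chi)$ and $\phi\sigma^2\leq-(\rho\chi\psi)'$ in $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $Q=y^2+10y+32$ and $G=(y(y+8)/Q)^{1/2}$. Then $\sigma_G:=\rho G'/G=\frac{2y^2+64y+256}{(y+8)Q}$, and
$$
\dot\sigma_G+\sigma_G+\sigma_G^2-2+y(1-G^2)=\frac{2y\,[5y^4+48(y^3-y^2-16y)+2048]}{(y+8)^2Q^2}.
$$
This is positive, because $y^3-y^2-16y=(y-\frac83)^2(y+\frac{13}3)-\frac{832}{27}>-31$. So $G$ is a subsolution of \eqref{ODE}, and $q=G/g$ satisfies
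$$
(\rho^2g^2q')'\geq\lambda\rho^2g^4q(q^2-1).
$$
At the right end of $I$, the limit of $q$ is at most $1$. If $\sup q>1$, the supremum is therefore attained at an earlier point $\rho_0\geq0$, where $\rho^2g^2q'=0$. Then $q$ increases to the right of $\rho_0$, which is absurd. Hence $g\geq G$, i.e., $\chi\leq(2y+32)/Q$. The last three bounds in \eqref{polygon} now reduce to $(y-16)^2\geq0$, $y^2-18y+96\geq0$ and $y^2\geq0$.

(b) Near $0$ we have $\sigma<\psi$, so $\dot\sigma<0$ by the last equation in \eqref{sig}. At a first zero $\rho_*$, the same equation gives $\sigma\geq\psi$, while $(\sigma-\psi)'=-\psi'>0$. Thus $\sigma-\psi$ and $\rho g^2\dot\sigma$ are positive just after $\rho_*$. As long as both are positive, both increase.

(c) For a constant $C$, the function $h_C=\sigma-C\chi$ vanishes at $0$ and satisfies
\begin{equation}\label{hC}
\ddot h_C+(1+2\sigma)\dot h_C=2g^2\big[y\,h_C-\gamma+C(2+3\sigma^2)\big].
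\end{equation}
At the right end of $I$, $\liminf h_1\geq0$. Suppose that $h_1$ has a negative interior minimum. At that point $\dot\sigma=-2\sigma g^2$ and $1-\sigma>g^2$, so
$$
\gamma=\frac v{g^2}=2\sigma+\frac{(1-\sigma)(2+\sigma)}{g^2}>2+3\sigma>2+3\sigma^2 .
$$
Then \eqref{hC} gives $\ddot h_1<0$, a contradiction. Hence $\sigma\geq\chi$, and $y(\sigma-\psi)\geq-\gamma\chi\geq-4\chi$. The second bound follows by integrating
$$
\big(\rho g^2(\dot\sigma+\tfrac85g^2)\big)'=g^4\big[2y(\sigma-\psi)+\tfrac85(1+4\sigma)\big]\geq\tfrac85g^4(1-\chi)\geq0 .
$$

(d) We have $\int_1^\infty\sigma\frac{d\rho}\rho=-\log g(1)<\infty$, so (b) shows that $\dot\sigma<0$ and that $\sigma$ decreases from $1$ to $0$. Thus $h_2$ vanishes at $0$ and at $\infty$. It has no positive maximum, by \eqref{hC} and $\gamma\leq4$. So $\sigma\leq2\chi$. Finally, $\chi\psi=\phi-2+g^2$ gives
$$
-(\rho\chi\psi)'-\phi\sigma^2=\phi\big[2\sigma\chi(1-\chi)-(\sigma-\chi)^2\big].
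$$
This is nonnegative, since $0\leq\sigma-\chi\leq\sigma$ and $\sigma-\chi\leq\min(\chi,1-\chi)\leq2\chi(1-\chi)$.
\end{proof}

The second lemma describes $f_\eps$ on both sides of $\rho=1$.

\begin{lemma}\label{lem:f}
Let $\lambda\geq18$, $g=f_\eps$ and $\beta=\frac12(\rho^2-1)$. Then $g$ is defined on $[0,1+\frac3\lambda]$, and the following estimates hold.
\begin{enumerate}[(a)]
\item $\int_0^1K\,\frac{d\rho}\rho\leq1.95$.
\item For $1-\frac3\lambda\leq\rho\leq1$: $\quad g^2\geq\rho$, $\quad g'\leq\frac1{2\rho^2}$, $\quad\Pi\leq\frac12\lambda\beta^2$.
\item For $1\leq\rho\leq1+\frac3\lambda$:
$$
g\leq1.12,\qquad g'\leq1.05,\qquad \dot\sigma>0,\qquad \Pi\leq0.7\lambda\beta^2,\qquad K\leq\rho^2(2+0.7\lambda\beta)^2 .
$$
\end{enumerate}
\end{lemma}

\begin{proof}
{\it Step 1: The slope.} The function $H=\lambda\rho^4g'^2+2v-\frac12v^2$ vanishes at $0$, and $\dot H=2v(2-v)$ by \eqref{sig}. We always have $v(2-v)\leq1$. If $y\leq1$, then $v\leq y$ gives $v(2-v)\leq y(2-y)$. Since $0\leq v\leq4$ in $(0,1]$, we find there
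$$
\lambda\rho^4g'^2\leq H\leq\int_0^1(2-y)\,dy+\int_1^\lambda\frac{dy}y=\frac32+\log\lambda<\frac\lambda4 .
$$
So $g'<\frac1{2\rho^2}$ in $(0,1]$. In particular $\sigma(1)<\frac12$ and $\dot\sigma(1)>0$. Thus the point $\rho_*$ of Lemma \ref{lem:prof}(b) exists and lies in $(0,1)$.

\step{Step 2: Proof of (a) and (b).} In $(0,\rho_*)$ we have $K\leq\frac85\frac{|\dot\sigma|}{1+\sigma}$. In $(\rho_*,1)$ we have $g^2(1+\sigma)\geq g^2(1+\psi)=1$, so $K\leq(2-\sigma-\sigma^2)\dot\sigma$. Therefore
$$
\int_0^1K\frac{d\rho}\rho\leq\frac85\log2+\int_0^{1/2}(2-\sigma-\sigma^2)\,d\sigma=\frac85\log2+\frac56<1.95 .
$$
The function $2\sigma-1$ changes sign once in $(0,1)$, from positive to negative. Hence $g^2/\rho$ first increases and then decreases. It equals $1$ at $\rho=1$. It is at least $1$ at $\rho=\frac12$, where $y\geq4$ and $g^2\geq\frac y{y+4}$. So $g^2\geq\rho$ in $[\frac12,1]$.

For $1-\frac3\lambda\leq\rho\leq1$, we use $\rho^{-2}-1\geq2(1-\rho)$ and $\lambda(1-\rho^2)\leq6$ to get
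$$
\Pi=\psi\Big(\frac\lambda2\chi-2(\rho^{-2}-1)\Big)\leq\frac{(1-\rho)^2}\rho\Big(\frac\lambda2-4\Big)\leq\frac\lambda2\rho(1-\rho)^2\leq\frac\lambda2\beta^2 .
$$

\step{Step 3: Growth beyond $\rho=1$.} Write $\rho=1+d$ with $0<d\leq\frac3\lambda\leq\frac16$. We claim that
\begin{equation}\label{growth}
g-1\leq\tfrac12d+\tfrac54d^2 .
\end{equation}
This holds for small $d$, as $g'(1)<\frac12$. As long as it holds, $g\leq\min(\rho,1.12)$. So wherever $g'\geq\frac12$,
$$
g''=\frac2\rho\Big(\frac g\rho-g'\Big)+\lambda g(g+1)(g-1)\leq1+2.4\,\lambda\big(\tfrac12d+\tfrac54d^2\big).
$$
Integrating twice, we obtain $g'\leq\frac12+d+\lambda d^2(0.6+d)\leq1.05$ and
$$
g-1\leq\tfrac12d+\tfrac12d^2+\lambda d^3\big(0.2+\tfrac d4\big)\leq\tfrac12d+1.225\,d^2 .
$$
This improves \eqref{growth}. By continuation, $g$ exists and \eqref{growth} holds up to $d=\frac3\lambda$.

\step{Step 4: The bounds on $\Pi$ and $K$ in (c).} Let $S=\sinh(\log g)$. By \eqref{growth}, $0\leq S\leq g-1\leq(\frac12+d)\beta$. Also $\frac4{\lambda g\rho^2}\geq\frac{4d}{3g\rho^2}\geq0.87d$. Thus
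$$
\Pi=2\lambda S\Big(S-\frac{4\beta}{\lambda g\rho^2}\Big)\leq2\lambda\beta^2\big(\tfrac12+d\big)\big(\tfrac12+0.13d\big)\leq0.7\lambda\beta^2 .
$$
Next, let $\theta=S/\sinh(\log\rho)=\rho S/\beta\leq\frac79$ and $\xi=\lambda\beta\leq\frac{13}4$. Since $g\leq\rho$ and $\sigma$ increases beyond $1$, we have $\theta\leq\frac{\log g}{\log\rho}\leq\sigma$. Moreover $-v=2\rho g\theta\xi$. Hence \eqref{sig} gives
$$
0<\frac{\dot\sigma}{\rho g\sqrt{1+\sigma}}\leq\frac{2-\theta-\theta^2+2\theta\xi}{\sqrt{1+\theta}}\leq2+0.7\xi .
$$
The last inequality is affine in $\xi$ and clear at $\xi=0$. At $\xi=\frac{13}4$, its left side increases with $\theta$ and is less than $4.26$ for $\theta=\frac79$, while its right side is $4.275$.
\end{proof}

\section{Pohozaev identities centred at a zero}\label{sec:poh}

Let $u$ solve \eqref{GL} and vanish at a point $ae$, where $0\leq a<1$ and $e\in\bS^2$. For $x\in\overline B\setminus\{ae\}$ we set
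$$
\rho=|x-ae|,\quad \omega=\frac{x-ae}\rho,\quad \mu=\omega\cdot e,\quad L=1+a,\quad \zeta=1+x\cdot e=L+\rho\mu .
$$
The profile $g$, and all functions attached to it, are evaluated at this $\rho$. On $\partial B$ we write $t=x\cdot e$, so that $\rho^2=1-2at+a^2$ and $2a\zeta=L^2-\rho^2$. There we use the nonnegative functions
$$
c=\omega\cdot x=\frac{1-at}\rho,\qquad j=\frac1c-c=\frac{a^2(1-t^2)}{\rho(1-at)},\qquad m=\frac{a(1-t^2)}{2\rho}.
$$
Let $\av{\cdot}$ denote the average over $\partial B$. For $h=h(\rho)$ and $a>0$,
\begin{equation}\label{avg}
\av h=\frac12\int_{-1}^1h\,dt=\frac1{2a}\int_{1-a}^Lh\,\rho\,d\rho,\qquad \av{th}=-\av{mh'},
\end{equation}
the last formula being an integration by parts in $t$. Since $2\rho c=\rho^2+1-a^2$, direct integration gives
\begin{equation}\label{moments}
\av c=1-\frac{a^2}3,\quad \av{\frac c{\rho^2}}=1,\quad \av{\zeta c+m}=1+\frac a3-\frac{a^2}3-\frac{a^3}5,\quad \av{\frac{\zeta c+m}{\rho^2}}=L .
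\end{equation}

\begin{proposition}\label{prop:poh}
Let $g$ be $F_\eps$ or $f_\eps$, assumed to be defined on $[0,L]$. Set $w=u/g$ and
$$
\cD=\frac1\rho\Big[2(1+2\sigma)|\partial_\rho w|^2+\lambda(1+\sigma)g^2(1-|w|^2)^2\Big],\qquad \vartheta=\phi-\frac{2\rho}{L+\rho}\,\phi(L).
$$
Then
\begin{equation}\label{P0}
\frac1{4\pi}\int_B\cD\,dx\leq-\frac23a^2+\av{c\,\Pi+j\phi(1+k^2)}
\end{equation}
and, if $a>0$,
\begin{multline}\label{P1}
\frac1{4\pi}\int_B\Big[\zeta\cD+\frac{2\mu\dot\sigma}{\rho^2}(1-|w|^2)\Big]dx\leq-\frac43a-\frac23a^2-\frac25a^3+\frac{a^4}3\max_{[1,L]}\phi k^2\\
+\av{(\zeta c+m)\Pi+\frac{2m\psi\dot\sigma}{\rho^2}+\zeta j\vartheta+\phi k^2(\zeta j-m)_+}.
\end{multline}
\end{proposition}

\begin{proof}
{\it Step 1: The identity for the quotient.} This step is the computation of \cite{Mi,MP,Pi}. Away from $ae$,
$$
\Delta w+2k\,\partial_\rho w+\frac2{\rho^2}w+\lambda g^2(1-|w|^2)w=0 .
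$$
Consider the vector field
$$
Z=\Big[|\nabla w|^2-\frac2{\rho^2}|w|^2+\frac\lambda2g^2(1-|w|^2)^2\Big]\omega-2\,\partial_\rho w\cdot\nabla w,
$$
where the last scalar product is taken in $\R^M$. Since $\nabla\omega=(\mathrm{Id}-\omega\otimes\omega)/\rho$,
\begin{align*}
\dv Z&=\frac2\rho|\partial_\rho w|^2+\frac\lambda\rho(1+\sigma)g^2(1-|w|^2)^2\\
&\qquad-2\,\partial_\rho w\cdot\Big[\Delta w+\frac2{\rho^2}w+\lambda g^2(1-|w|^2)w\Big]=\cD .
\end{align*}

\step{Step 2: The tilted identity.} The stress tensor of $u$,
$$
T_{il}=\Big(|\nabla u|^2+\frac\lambda2(1-|u|^2)^2\Big)\delta_{il}-2\,\partial_iu\cdot\partial_lu,
$$
is symmetric and divergence free. Substituting $w=u/g$ in $Z$, we find
\begin{equation}\label{Zu}
Z=\phi\,T\omega+\phi k\,\nabla|u|^2-\Big[\phi\Big(k^2+\frac{2-v}{\rho^2}\Big)|u|^2+\frac\lambda2(\phi-g^2)\Big]\omega .
\end{equation}
By \eqref{sig},
\begin{equation}\label{phik}
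(\phi k)'=\phi\Big(\frac{2\dot\sigma}{\rho^2}-k^2-\frac{2-v}{\rho^2}\Big).
\end{equation}
Define $\Theta(\rho)$ and $\Xi(\rho)$ by
$$
\Theta'=-\phi,\qquad \Xi'=\frac{2\dot\sigma}{\rho^2}+\frac\lambda2(\phi-g^2),\qquad \Theta(L)=\Xi(L)=0 .
$$
Then \eqref{Zu} becomes
$$
Z=-T\nabla\Theta+\nabla\big(\phi k|u|^2-\Xi\big)+\frac{2\dot\sigma}{\rho^2}(1-|w|^2)\,\omega .
$$
So, apart from the last term, $e\cdot Z$ is itself a divergence. This is what allows us to insert the weight $\zeta$. Indeed, the field
$$
Y=\zeta Z+\Theta\,Te+\big(\Xi-\phi k|u|^2\big)e
$$
satisfies
$$
\dv Y=\zeta\cD+\frac{2\mu\dot\sigma}{\rho^2}(1-|w|^2).
$$

\step{Step 3: There is no flux at the zero.} Since $u(ae)=0$, the map $w$ is $C^1$ in the variables $(\rho,\omega)$ up to $\rho=0$, where it equals $A\omega$ with $A=\nabla u(ae)$. In particular, $\dv Z$ and $\dv Y$ are integrable. The flux of $Z$ through a small sphere centred at $ae$ tends to
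$$
\int_{\bS^2}\big(|\nabla_{\bS^2}(A\omega)|^2-2|A\omega|^2\big)\,d\omega=0 .
$$
The same holds for $Y$, because $Y-LZ=O(1/\rho)$. Thus the left sides of \eqref{P0} and \eqref{P1} equal $\av{Z\cdot x}$ and $\av{Y\cdot x}$.

\step{Step 4: Proof of \eqref{P0}.} On $\partial B$, write $\partial_\nu u=pu+q$ with $p\in\R$ and $q\perp u$. Let $X\in\R^3$ have normal component $X_\nu>0$ and tangential part $X_\tau$, and let $b\in\R$. The boundary condition gives
\begin{equation}\label{square}
\begin{split}
x\cdot TX+2bp&=(2-p^2-|q|^2)X_\nu-2q\cdot X_\tau+2bp\\
&\leq2X_\nu+\frac{|X_\tau|^2+b^2}{X_\nu}.
\end{split}
\end{equation}
Set $\Psi=2(1-\rho^{-2})+\Pi$. When $|u|=1$, the square bracket in \eqref{Zu} equals $\phi k^2+2\phi-\Psi$. Taking $X=\phi\omega$ and $b=\phi k$, we obtain
$$
Z\cdot x\leq c\Psi+j\phi(1+k^2).
$$
Together with \eqref{moments}, this proves \eqref{P0}.

\step{Step 5: Proof of \eqref{P1}.} At points of $\partial B$ other than $-e$, we take $b=\zeta\phi k$ and
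$$
X=\zeta\phi\,\omega+\Theta e=\frac{\zeta\phi}\rho(x-\delta e),\qquad \delta=a-\frac{\rho\Theta}{\zeta\phi}.
$$
Since $\phi$ decreases, $\phi(L)(L-\rho)\leq\Theta\leq\phi\,(L-\rho)$. As $2a\zeta=L^2-\rho^2$, it follows that $0\leq\delta\leq a$ and $\phi\delta\leq a\vartheta$. In particular $X_\nu=\zeta\phi(1-\delta t)/\rho>0$, and \eqref{square} yields
$$
Y\cdot x\leq\frac{|X_\tau|^2+b^2}{X_\nu}+\zeta c\,(\Psi-\phi k^2)+t\,(2\Theta+\Xi-\phi k).
$$
By \eqref{phik}, $(2\Theta+\Xi-\phi k)'=\phi k^2-\Psi-2\psi\dot\sigma/\rho^2$. Hence \eqref{avg} gives
$$
\av{Y\cdot x}\leq\av{(\zeta c+m)\Psi+\frac{2m\psi\dot\sigma}{\rho^2}+\frac{|X_\tau|^2}{X_\nu}+\phi k^2\Big(\frac{\zeta\rho}{1-\delta t}-\zeta c-m\Big)}.
$$
We treat the first, third and fourth terms in turn. By \eqref{moments},
$$
\av{2(\zeta c+m)(1-\rho^{-2})}=-\tfrac43a-\tfrac23a^2-\tfrac25a^3 .
$$
Since $\delta/(1-\delta t)$ increases with $\delta$,
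$$
\frac{|X_\tau|^2}{X_\nu}=\frac{\zeta\phi\,\delta^2(1-t^2)}{\rho(1-\delta t)}\leq\zeta j\,\frac{\phi\delta}a\leq\zeta j\vartheta .
$$
If $t\geq0$, the factor multiplying $\phi k^2$ is at most $\zeta j-m$. If $t<0$, then $\rho>1$ and this factor is at most
$$
\zeta(\rho-c)-m=\frac{a\zeta(2a-\zeta)}{2\rho}\leq\frac a2\,\zeta(2a-\zeta)_+ .
$$
The last function has average $a^4/3$, and \eqref{P1} follows.
\end{proof}

To bound the left sides from below, we complete the square in $1-|w|^2$. For every constant $\tau\geq0$, this gives
\begin{equation}\label{bulk}
(\zeta+\tau)\cD+\frac{2\mu\dot\sigma}{\rho^2}(1-|w|^2)\geq-\frac{\mu^2K}{\lambda(\zeta+\tau)\rho^3}\quad\text{in }B\setminus\{ae\} .
\end{equation}
The inequalities obtained in this way no longer involve $u$. They are constraints on $a$ and $\lambda$ alone.

\section{Uniqueness. Proof of Theorems \ref{thm:main} and \ref{thm:zero}}\label{sec:proof}

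\subsection{The range $\eps^{-2}\leq18$}

\begin{proposition}\label{prop:small}
If $M\geq3$ and $\lambda\leq18$, then $u_\eps$ is the only solution of \eqref{GL}.
\end{proposition}

\begin{proof}
{\it Step 1: Reduction to radial functions.} Let $u$ be a solution and $h=u-u_\eps$. Subtracting the two equations and multiplying by $h$, we get
$$
\int_B\Big[|\nabla h|^2-\lambda(1-f_\eps^2)|h|^2+\lambda\big(|h|^2+2u_\eps\cdot h\big)\big(|h|^2+u_\eps\cdot h\big)\Big]dx=0 .
$$
The product of the last two parentheses is at least $-\frac14(u_\eps\cdot h)^2$. Write $h=h_0+h_1$, where $h_0(|x|)$ is the spherical mean of $h$. Then $(u_\eps\cdot h)^2\leq\frac43(u_\eps\cdot h_0)^2+4f_\eps^2|h_1|^2$, and the spherical mean of $(u_\eps\cdot h_0)^2$ is at most $\frac13f_\eps^2|h_0|^2$. Therefore
\begin{equation}\label{split}
\int_B\Big[|\nabla h_0|^2-\lambda\big(1-\tfrac89f_\eps^2\big)|h_0|^2\Big]dx+\int_B\Big[|\nabla h_1|^2-\lambda|h_1|^2\Big]dx\leq0 .
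\end{equation}
The components of $h_1$ are orthogonal to the first Dirichlet eigenfunction of $B$, which is radial. The second eigenvalue is $(4.493\ldots)^2>18$. So the second integral is positive unless $h_1=0$.

\step{Step 2: A factorization argument.} Let $y=\lambda|x|^2\in[0,18)$, $Q=y^2+10y+32$ and $\varphi=\frac{18-y}{9+y}>0$. Then
$$
-\Delta\varphi=\lambda\,\frac{54(27-y)}{(9+y)^3},\qquad 1-\frac89f_\eps^2\leq\frac{y^2+26y+288}{9Q},
$$
the inequality coming from Lemma \ref{lem:prof}(a). Hence
$$
-\Delta\varphi-\lambda\big(1-\tfrac89f_\eps^2\big)\varphi\geq\frac{\lambda y\,(y^4+26y^3-441y^2+486y+7776)}{9Q(9+y)^3}.
$$
The quartic equals $(y-\frac{15}2)^2(y^2+41y+117)+\frac34(y^2-87y+1593)$, which is positive on $[0,18]$. Factorizing $h_0=\varphi\cdot(h_0/\varphi)$, and using density and Fatou's lemma, we have $\int_B|\nabla h_0|^2\geq\int_B\frac{-\Delta\varphi}\varphi|h_0|^2$. So the first integral in \eqref{split} is positive unless $h_0=0$. We conclude that $h=0$.
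\end{proof}

\subsection{Every zero is close to the centre}

\begin{proposition}\label{prop:near}
Let $M\geq3$ and $\lambda\geq18$. If a solution of \eqref{GL} vanishes at $ae$, then $\lambda a<3$.
\end{proposition}

\begin{proof}
We may assume $a>0$. We apply \eqref{P1} with $g=F_\eps$. By Lemma \ref{lem:prof},
$$
\psi\dot\sigma\leq0,\qquad \vartheta\leq\psi+\frac{L-\rho}{L+\rho},\qquad \max_{[1,L]}\phi k^2\leq4\psi(1)^2\leq4\Big(\frac4{18}\Big)^2<0.2 .
$$

\step{Step 1: The interior term.} By \eqref{polygon}, $v+2\chi\leq3$. Since $\sigma^2\leq2\chi$, we get $|\dot\sigma|=v-2+\sigma+\sigma^2\leq1+\sigma$. Hence $K\leq\frac85\frac{|\dot\sigma|}{1+\sigma}\leq\frac85$ and $\int_0^\infty K\frac{d\rho}\rho\leq\frac85\log2$. We use \eqref{bulk} with $\tau=0$ and enlarge $B$ to $\{\rho<L\}$. Note that
$$
\frac12\int_{-1}^1\frac{\mu^2\,d\mu}{L+\rho\mu}=\frac1L\sum_{i\geq0}\frac{(\rho/L)^{2i}}{2i+3},\qquad \sum_{i\geq1}\frac1{2i(2i+3)}=\frac49-\frac{\log2}3 .
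$$
We use the integral bound on $K$ for $i=0$ and the pointwise bound for $i\geq1$. It follows that the left side of \eqref{P1} is at least $-\frac{32}{45\lambda L}\geq-\frac{0.72}{\lambda L}$.

\step{Step 2: The terms containing $j$.} As functions of $\rho\in[1-a,L]$, we have $\zeta'=-\rho/a$ and $(\rho c)'=\rho$. Using $1+c^{-2}\geq2c+j/c$ and then $a\zeta+\rho c=L$, we get
\begin{align*}
\Big(\frac{\zeta j}\rho\Big)'&=-\frac ja+\frac\zeta\rho\Big(\frac{2c}\rho-1-\frac1{c^2}\Big)\\
&\leq\frac{2\zeta c(1-\rho)}{\rho^2}-\zeta j\Big(\frac1{a\zeta}+\frac1{\rho c}\Big)\leq\frac{2\zeta c(1-\rho)}{\rho^2}-\frac{4\zeta j}L .
\end{align*}
The function $j$ vanishes at both endpoints. So Lemma \ref{lem:prof}(d), \eqref{avg} and an integration by parts give
$$
\av{\zeta j\phi k^2}\leq\av{\chi\psi\Big(\frac{\zeta j}\rho\Big)'}\leq\av{\zeta c\,\frac{2\chi\psi(1-\rho)}{\rho^2}-\zeta j\,\frac{4\chi\psi}L}.
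$$
Next, $\psi(1-4\chi/L)\leq L/11$. Indeed, this means $44\chi^2-L(11+L)\chi+L^2\geq0$, and the discriminant is negative for $L\leq2$. Setting $\Pi^*=\Pi+2\chi\psi(1-\rho)_+/\rho^2$, we conclude that the average in \eqref{P1} is at most
\begin{equation}\label{twoavg}
\av{(\zeta c+m)\Pi^*}+\av{\zeta j\Big(\frac{L-\rho}{L+\rho}+\frac L{11}\Big)}.
\end{equation}
We have $j\leq a^2(1+a^2)/\rho$, because $1-t^2\leq(1+a^2)(1-at)$. Moreover $\av{\zeta/\rho}=1+\frac a3$ and $\langle\frac\zeta\rho\frac{L-\rho}{L+\rho}\rangle=\frac{2a}3$. So the second average in \eqref{twoavg} is at most $\frac1{11}a^2(1+a^2)(1+9a)$.

\step{Step 3: A pointwise bound on $\Pi^*$.} With $s=\rho^{-2}$, we have $\lambda\Pi^*=\gamma P$, where
$$
P=2s-2s^2+\frac v2s^2+2\chi\,(s^2-s^{3/2})_+ .
$$
We claim that $P\leq1.26$. If $s\leq1$, then $P\leq2s-\frac67s^2\leq\frac76$. Let $s\geq1$. The expression $P$ is affine and nondecreasing in $\chi$ and $v$. Under the constraints \eqref{polygon}, it is largest when $(\chi,v)$ is one of the vertices $(\frac3{14},\frac{16}7)$, $(\frac12,2)$, $(1,0)$. The corresponding values are
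$$
2s-\tfrac37(s^2+s^{3/2}),\qquad 2s-s^{3/2}\leq\tfrac{32}{27},\qquad 2s-2s^{3/2}\leq0 .
$$
Inserting the tangent line bound $s^{3/2}\geq1.8s-0.864$ in the first one leaves a quadratic with maximum less than $1.251$. This proves the claim.

By Lemma \ref{lem:prof}(a) and the inequality $\frac{25}{8+y}\leq\frac48+\frac9y$, we have $\gamma\leq2.32+\frac{5.76}{\lambda\rho^2}$. Thus \eqref{moments} yields
$$
\av{(\zeta c+m)\Pi^*}\leq\frac{1.26}\lambda\Big[2.32\Big(1+\frac a3-\frac{a^2}3\Big)+\frac{5.76\,L}\lambda\Big].
$$

\step{Step 4: Conclusion.} We insert Steps 1--3 in \eqref{P1}, use $1/L\leq1-a+a^2$ and $a^5\leq a^4$, and divide by $a$. The result is
\begin{equation}\label{final1}
\frac43\leq\frac{3.65+0.26a+7.26(1+a)/\lambda}{\lambda a}-0.57a+0.42a^2+a^3 .
\end{equation}
Suppose that $\lambda a\geq3$.

\smallskip
\noindent{\it Case 1: $a\leq\frac16$.} Since $\frac1\lambda\leq\frac a3$, the right side of \eqref{final1} is at most
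$$
1.22+0.33a+1.23a^2+a^3<1.32 .
$$

\noindent{\it Case 2: $a\geq\frac16$.} Since $\lambda\geq18$, it is at most
$$
\frac{0.226}a+0.04-0.57a+0.42a^2+a^3 .
$$
This function is convex, and it is less than $1.32$ at $a=\frac16$ and at $a=1$.

\smallskip
Both cases contradict \eqref{final1}.
\end{proof}

\subsection{Every zero is the centre}

\begin{proposition}\label{prop:centre}
Let $M\geq3$ and $\lambda\geq18$. If a solution of \eqref{GL} vanishes at $ae$, then $a=0$.
\end{proposition}

\begin{proof}
Suppose that $a>0$ and let $\Lambda=\lambda a$. By Proposition \ref{prop:near}, $0<\Lambda<3$ and $a<\frac16$. We take $g=f_\eps$. Lemma \ref{lem:f} shows that $g$ is defined on $[0,L]$, and parts (b) and (c) of that lemma apply on $\partial B$, where $|\rho-1|\leq a<\frac3\lambda$.

We add $1/\Lambda$ times \eqref{P0} to \eqref{P1}, use \eqref{bulk} with $\tau=1/\Lambda$, and divide by $a$. The term $(\zeta j-m)_+$ vanishes, since $\zeta j=\frac{2a\zeta}{1-at}\,m\leq\frac45m$. We obtain
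\begin{equation}\label{final2}
\frac43\leq I_1+I_2+I_3+I_4,
\end{equation}
where
\begin{align*}
I_1&=\frac1a\av{\Big(\Big(\zeta+\frac1\Lambda\Big)c+m\Big)\Pi},\qquad\qquad
I_2=\frac1{4\pi}\int_B\frac{\mu^2K}{(1+\Lambda\zeta)\rho^3}\,dx,\\
I_3&=\frac1a\av{\frac{2m\psi\dot\sigma}{\rho^2}+\zeta j\vartheta}-\frac23a+\frac{a^3}3\max_{[1,L]}\phi k^2,\\
I_4&=\frac1\lambda\Big(\frac{\av{j\phi(1+k^2)}}{a^2}-\frac23\Big).
\end{align*}

\step{Step 1: Estimate of $I_1$.} On $\partial B$ we have $\beta=as$ with $s=\frac a2-t$. By Lemma \ref{lem:f}, $\Pi\leq a\Lambda(\frac12s^2+\frac15s_+^2)$. As $c\leq1$,
$$
I_1\leq\tfrac12\av{(1+\Lambda\zeta)s^2}+\tfrac15\av{(1+\Lambda\zeta)s_+^2}+0.7\Lambda\av{ms^2}.
$$
With $b=1+\frac a2\leq\frac{13}{12}$, we compute
$$
\av{(1+\Lambda\zeta)s^2}=(1+\Lambda)\Big(\frac13+\frac{a^2}4\Big)-\frac{\Lambda a}3,\qquad \av{(1+\Lambda\zeta)s_+^2}=\frac{b^3}6+\frac{\Lambda b^4}{24}.
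$$
Also $m\leq\frac35a(1-t^2)$, so $\av{ms^2}\leq\frac35a(\frac2{15}+\frac{a^2}6)\leq0.083a$. Since $\frac{a^2}8-\frac a6+0.7\cdot0.083a<0$, it follows that
$$
I_1\leq\frac16+\frac{a^2}8+\frac{b^3}{30}+\Lambda\Big(\frac16+\frac{b^4}{120}\Big)\leq0.213+0.179\Lambda .
$$

\step{Step 2: Estimate of $I_2$.} We have $\zeta\geq1+\rho\mu$, and $\int_{-1}^1\frac{\mu^2d\mu}{1+\Lambda+\Lambda\rho\mu}$ increases with $\rho\in[0,1]$. By Lemma \ref{lem:f}(a), the region $\{\rho\leq1\}$ contributes at most $1.95\,J(\Lambda)$, where
$$
J(\Lambda)=\frac12\int_{-1}^1\frac{\mu^2\,d\mu}{1+\Lambda(1+\mu)} .
$$
The function $J$ is convex, with $J(0)=\frac13$ and $J(3)=\frac{8\log7-12}{27}<0.1322$.

In $B\cap\{\rho>1\}$, the inequality $\rho^2+2a\rho\mu+a^2<1$ implies $\mu<0$ and $\beta\leq a|\mu|(1+\frac a2)$. So $\xi=\lambda\beta\leq\frac{13}{12}\Lambda|\mu|$ there, and also $\zeta\geq1-|\mu|$. By Lemma \ref{lem:f}(c),
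$$
K\frac{d\rho}\rho\leq\frac1\lambda(2+0.7\xi)^2\,d\xi .
$$
The increasing function $(2+0.7\xi)^2$ has mean less than $10.3$ on $[0,\frac{13}4]$. Since $\frac\Lambda{1+\Lambda(1-|\mu|)}\leq\frac3{4-3|\mu|}$, this region contributes at most
$$
\frac{10.3}{18}\cdot\frac{13}{12}\cdot\frac32\int_0^1\frac{\mu^3\,d\mu}{4-3\mu}<0.16,
$$
the integral being $\frac{64}{81}(\log4-\frac{75}{64})<0.17$. A convex function on $[0,3]$ is largest at an endpoint, so
$$
I_1+I_2\leq0.213+0.179\Lambda+1.95J(\Lambda)+0.16\leq1.168 .
$$

\step{Step 3: Estimates of $I_3$ and $I_4$.} On $\partial B$ we have $\rho\geq1-at\geq\frac56$. Hence $j\leq1.44a^2(1-t^2)$, and both $\av j$ and $\av{\zeta j}$ are at most $0.96a^2$. By Lemma \ref{lem:f}, and since $\phi k^2=\phi^2g'^2$,
$$
\phi\leq1.2,\ \ \phi k^2\leq0.75\ \text{ if }\rho\leq1;\qquad \phi\leq1,\ \ \phi k^2\leq1.11\ \text{ if }\rho\geq1 .
$$
In particular, $\vartheta\leq1.2-\frac56(1.12)^{-2}\leq0.54$.

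If $\rho\geq1$, then $\psi\dot\sigma\leq0$. If $\rho<1$, then $\dot\sigma\leq2$ and $0<\psi\leq\frac{1-\rho}\rho\leq\frac{at}\rho$. Therefore
$$
\av{\frac{2m\psi\dot\sigma}{\rho^2}}\leq2\Big(\frac65\Big)^4a^2\av{t_+(1-t^2)}=0.5184\,a^2 .
$$
Altogether,
\begin{align*}
I_3&\leq\big(0.5184+0.54\cdot0.96-\tfrac23\big)a+0.37a^3\leq0.064,\\
I_4&\leq\tfrac1{18}\big(2.11\cdot0.96-\tfrac23\big)\leq0.076 .
\end{align*}

\step{Step 4: Conclusion.} The right side of \eqref{final2} is at most $1.168+0.064+0.076=1.308<\frac43$, a contradiction.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem \ref{thm:zero}]
By Proposition \ref{prop:small}, we may assume $\lambda\geq18$. Then $u(0)=0$ by Proposition \ref{prop:centre}. We apply \eqref{P0} with $a=0$ and $g=f_\eps$. On $\partial B$ we have $\rho=1$ and $\Pi=j=0$, so $\cD\equiv0$. Thus $u/f_\eps$ is constant along the rays from the origin, and the boundary condition gives $u=u_\eps$.
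\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A continuous map $\overline B\to\R^3$ that equals the identity on $\partial B$ has a zero, by Brouwer's theorem. So Theorem \ref{thm:zero} applies to every solution.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:sheet}]
We show that $u$ does not depend on $z$, following the classical argument of Casten-Holland \cite{CH} and Matano \cite{Ma}. The map $u$ satisfies the Neumann condition on $B\times\partial(0,1)^n$. By even reflections, it extends to a bounded solution in $B\times\R^n$, which is smooth up to the boundary.

Fix $i$ and let $h=\partial_{z_i}u$. This map solves the linearized system. It vanishes on $\partial B\times(0,1)^n$ and on the faces $\{z_i=0\}$ and $\{z_i=1\}$, and it has zero normal derivative on the other faces. Integrating by parts, we see that the second variation vanishes at $h$. By stability, $h$ minimizes the second variation, so it also satisfies the natural condition $\partial_{z_i}h=0$ on $\{z_i=0\}$. Thus $h$ has zero Cauchy data on this face, and $|\Delta h|\leq C|h|$. Unique continuation gives $h=0$.

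Hence $u=u(x)$ solves \eqref{GL}, and Theorems \ref{thm:main} and \ref{thm:zero} give $u=u_\eps$.
\end{proof}

\end{document}
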